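\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\makeatletter
\let\c@equation\c@theorem
\makeatother
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Fq}{\mathbb{F}_q}

\title{\Large $R(5,5,\ldots,5)\ge r^{3r/2-o(r)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $r$-colour Ramsey numbers of $K_4$ and $K_5$ are at least $r^{r-o(r)}$ and $r^{3r/2-o(r)}$, respectively. Up to the error term, each bound is the square root of the Erd\H{o}s--Szekeres upper bound.
\end{abstract}

\maketitle

\section{Introduction}
Write $R_r(k)=R(k,k,\ldots,k)$ for the least $N$ such that every colouring of the edges of $K_N$ with $r$ colours has a monochromatic $K_k$. Throughout, $\log$ is the logarithm to base~$2$.

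\begin{theorem}\label{t:main}
There is a constant $C$ such that, for $k\in\{4,5\}$ and all sufficiently large $r$,
\[
 R_r(k)>\Bigl(\sqrt r\;2^{-C\sqrt{\log r\,\log\log r}}\Bigr)^{(k-2)r}.
\]
In particular, $R_r(4)\ge r^{r-o(r)}$ and $R_r(5)\ge r^{3r/2-o(r)}$.
\end{theorem}

The basic upper bounds on Ramsey numbers come from passing repeatedly to a monochromatic neighbourhood, and a central question is how much this loses. For two colours it gives $R(5,5)\le 2R(4,5)=50$. Angeltveit and McKay reduced the bound to 48~\cite{AM48} and then to 46~\cite{AM46}, against Exoo's lower bound of 43~\cite{Ex}. For $r$ colours the argument of Erd\H{o}s and Szekeres~\cite{ES} gives $R_r(k)\le r^{(k-2)r+1}$. Theorem~\ref{t:main} shows that, for $K_4$ and $K_5$, this exponent is asymptotically within a factor of two of the truth. Thus
\[
 r^{3r/2-o(r)}\le R_r(5)\le r^{3r+1}.
\]

Until recently the lower bounds for fixed $k$ were only exponential in $r$; see Abbott~\cite{Ab}, Conlon and Ferber~\cite{CF} and Brada\v{c}~\cite{Br}. In 2026 OpenAI~\cite{OAI} proved that $R_r(3)\ge r^{r/3-o(r)}$, using a hat guessing strategy of Alon, Ben-Eliezer, Shangguan and Tamo~\cite{ABST}. The same bound then holds for $R_r(4)$, and a lexicographic product gives $R_r(5)\ge r^{2r/3-o(r)}$. Yang and Mao~\cite{YM} have since shown that $R_r(k)>r^{rk/80}$ for all $r\ge2$ and $k\ge3$. Our construction builds on theirs, as explained in Section~\ref{s:outline}.

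The proof is self-contained and uses no computation. The result is asymptotic in $r$, and it does not improve the bounds on $R(5,5)$ itself.

\section{Outline of the proof of Theorem \ref{t:main}}\label{s:outline}
Let $q$ be a prime, and order $\Fq$ as $0<1<\cdots<q-1$. A \emph{word} is an element of $\Fq^s$, and its coordinates are its \emph{letters}. We write $u\prec_j v$ if the words $u$ and $v$ first differ in position $j$ and $u_j<v_j$.

A \emph{test} on $\Fq^s$ is a function $F$ defined on the pairs $(u,v)$ such that $u\prec_j v$ for some~$j$. A set $S$ of words is \emph{homogeneous} for $F$ if, for every~$j$,
\[
 F(u,v)=F(u,v')\quad\text{whenever $u,v,v'\in S$, $u\prec_j v$ and $u\prec_j v'$.}
\]
Subsets of homogeneous sets are homogeneous. Most of our work goes into the following reduction.

\begin{theorem}\label{t:reduce}
Fix integers $s\ge1$, $k\ge3$ and $\kappa\ge1$. Suppose that for every prime $q$ there is a test on $\Fq^s$ which takes at most $\kappa q$ values and has no homogeneous set of $k$ words. Then there is a constant $C$ such that, for all sufficiently large $r$,
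\[
 R_r(k)>\Bigl(\sqrt r\;2^{-C\sqrt{\log r\,\log\log r}}\Bigr)^{sr}.
\]
\end{theorem}

Here is the idea. Nearly all the colours are \emph{main colours}, and a vertex consists of one word for each main colour. For each edge, each endpoint selects about $q$ main colours and guesses the value of the test on the two words of each selected colour. If a guess is right, the edge can take that colour. The rules ensure that a clique in a main colour yields a homogeneous set.

If all the guesses are wrong, then certain data at the two endpoints must lie in short lists. This lets us colour the edge with one of a small number of \emph{auxiliary colours}, each of which is triangle-free. We end up with $q\approx\sqrt r$. One factor of $q$ is lost because an edge can select only about a fraction $1/q$ of the main colours, and another because a guess is right only about once in $q$ attempts.

\medskip\noindent
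\textbf{Step 1:} For $s=2$ and $s=3$ we give an explicit test with at most $3q$ values and no homogeneous set of $s+2$ words.

\medskip\noindent
\textbf{Step 2:} We construct a large family of arrays of words, any two of which have many colours to select from.

\medskip\noindent
\textbf{Step 3:} We construct a guessing strategy with $q^{1+o(1)}$ guesses and lists of length $q^{o(1)}$.

\medskip\noindent
\textbf{Step 4:} We combine Steps 2 and 3 to define a colouring and prove Theorem~\ref{t:reduce}.

\medskip
Theorem~\ref{t:main} follows from Step~1 and Theorem~\ref{t:reduce}, with $k=s+2$ and $\kappa=3$.

Several ingredients come from earlier work. Palettes and the use of hat guessing come from~\cite{OAI}, and Lemma~\ref{l:digit} is a variant of an argument in~\cite{ABST}. From~\cite{YM} we take the notion of a test (their Claim~1), the encoding of words by successive palettes, the division of the colours into two kinds, and the device of adding two list positions to choose an auxiliary colour.

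There are two new ingredients. One is the test in Step~1. The other is to guess the value of a test one digit at a time, and to arrange the arrays in a grid of high dimension so that the earlier digits can be regarded as known. This avoids the lists of length about $q$ in~\cite{YM}, which lead to about $q^2$ guesses per edge.

\section{Step 1: A test for words of length two and three}
For words $u,v$ and a position $j$, put
\[
 \varphi_j(u,v)=(v_j-u_j)+\sum_{l>j}u_l(v_l-u_l)\in\Fq .
\]
This is an affine function of $v$ that vanishes at $v=u$. For $u\prec_j v$ define
\[
 F(u,v)=\begin{cases}
 (1,v_j)&\text{if }\varphi_j(u,v)=0,\\
 (2,v_j)&\text{if }\varphi_j(u,v)=v_j-u_j,\\
 (3,\varphi_j(u,v))&\text{otherwise.}
 \end{cases}
\]
The first two cases are exclusive since $v_j\ne u_j$. The test $F$ takes at most $3q$ values. If $u\prec_j v$, $u\prec_j v'$ and $F(u,v)=F(u,v')$, then the definition gives:
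\begin{itemize}
\item[(F1)] $\varphi_j(u,v)=\varphi_j(u,v')$;
\item[(F2)] if $\varphi_j(u,v)\in\{0,\,v_j-u_j\}$, then $v_j=v'_j$.
\end{itemize}

\begin{lemma}\label{l:line}
A homogeneous set has at most two words on any affine line.
\end{lemma}
\begin{proof}
Suppose it has three, and let $j$ be the first position that is not constant on the line. The three words have distinct letters in position $j$, so we can name them so that $u\prec_j v$ and $u\prec_j v'$. By (F1), the affine function $\varphi_j(u,\cdot)$ takes the same value at two points of the line. Hence it is constant on the line, and the constant is $\varphi_j(u,u)=0$. Now (F2) gives $v_j=v'_j$, a contradiction.
\end{proof}

\begin{lemma}\label{l:test}
For $s\in\{2,3\}$, a homogeneous set has at most $s+1$ words.
\end{lemma}
\begin{proof}
Write $u=(u_1,\bar u)$ with $\bar u\in\Fq^{s-1}$. Let $S$ be a nonempty homogeneous set. By (F1), for each $u\in S$, the words of $S$ whose first letter exceeds $u_1$ lie in an affine hyperplane $\Pi_u$ with normal vector $(1,\bar u)$. Let $A$ consist of the words of $S$ with least first letter, and put $T=S\setminus A$.

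First let $s=2$. Then $|A|\le2$ by Lemma~\ref{l:line}. If $|A|=1$, then $T$ lies on a line, so $|T|\le 2$. If $|A|=2$, then $T$ lies on two non-parallel lines, so $|T|\le1$. Therefore $|S|\le3$.

Now let $s=3$. Words of $S$ with a common first letter form a homogeneous subset of $\Fq^2$ when that letter is deleted, so there are at most three of them. If $|A|=3$, the three vectors $\bar u$ with $u\in A$ are not collinear, by Lemma~\ref{l:line}. The normals of the three planes $\Pi_u$ are then independent, so $|T|\le1$. If $|A|=2$, then $T$ lies on a line, so $|T|\le2$.

It remains to exclude the case $A=\{u\}$ and $|T|\ge4$. Here the first letter is not constant on $T$. So (F2) shows that $\varphi_1(u,v)\ne v_1-u_1$ for $v\in T$, that is,
\begin{equation}\label{e:nonzero}
 \bar u\cdot(\bar v-\bar u)\ne0\qquad\text{for all }v\in T .
\end{equation}
In particular $\bar u\ne0$, and $\bar v\ne\bar u$ for all $v\in T$.

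Let $A'$ consist of the words of $T$ with least first letter, and put $T'=T\setminus A'$. Since $\bar u\ne0$, the points of $\Pi_u$ with a given first letter form a line, so $|A'|\le2$. If $A'=\{v\}$, then $T'$ lies on the line $\Pi_u\cap\Pi_v$, so $|T'|\le2$. If $A'=\{v,v'\}$, then $\bar v'\ne\bar v$ and $\bar u\cdot(\bar v'-\bar v)=0$. Together with \eqref{e:nonzero}, this shows that $\bar u,\bar v,\bar v'$ are not collinear. Hence $\Pi_u\cap\Pi_v\cap\Pi_{v'}$ is a single point and $|T'|\le1$. In both cases $|T|\le3$, a contradiction.
\end{proof}

\section{Step 2: Arrays and palettes}
Let $p,m,L$ be positive integers and put $t=qm$. In this section we assume
\begin{equation}\label{e:arraycond}
 t\le 2^L\qquad\text{and}\qquad m\ge4pL .
\end{equation}
Write $[t]=\{1,\ldots,t\}$. An \emph{array} is a sequence $w=(w_c)_{c\in[t]}$ of words in $\Fq^s$. A \emph{stage} is a pair $\sigma=(j,h)\in[s]\times\Fq$, and the $sq$ stages are ordered lexicographically. The \emph{palette} of $w$ at stage $\sigma=(j,h)$ is
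\[
 P_\sigma(w)=\{c\in[t] : \text{the $j$th letter of $w_c$ is $h$}\}.
\]
An array is determined by its palettes.

\begin{lemma}\label{l:order}
Let $\sigma=(j,h)$ be the first stage at which the arrays $w$ and $w'$ have different palettes. If $c\in P_\sigma(w)\setminus P_\sigma(w')$, then $w_c\prec_j w'_c$.
\end{lemma}
\begin{proof}
The palettes at earlier stages agree. Hence $w_c$ and $w'_c$ agree before position $j$, and the $j$th letter of $w'_c$ is not less than $h$. That letter is not $h$ either, whereas the $j$th letter of $w_c$ is $h$.
\end{proof}

\begin{lemma}\label{l:arrays}
There is a set $\cA$ of at least $(q/2)^{st}$ arrays, all of whose palettes have size $m$, with the following property. If $w,w'\in\cA$ and $P_\sigma(w)\ne P_\sigma(w')$, then $|P_\sigma(w)\setminus P_\sigma(w')|\ge p$.
\end{lemma}
\begin{proof}
The multinomial coefficient $t!/(m!)^q$ is the largest of at most $(t+1)^q$ terms whose sum is $q^t$. So at least $q^{st}/(t+1)^{sq}$ arrays have all their palettes of size $m$.

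For an $m$-subset $P$ of $[t]$, at most $\sum_{i<p}t^{2i}\le t^{2p}$ of the $m$-subsets $P'$ satisfy $|P\setminus P'|<p$, counting $P$ itself. We can therefore partition the $m$-subsets greedily into at most $t^{2p}$ classes, so that $|P\setminus P'|\ge p$ for distinct $P,P'$ in the same class.

Record for each of our arrays the classes of its $sq$ palettes, and let $\cA$ consist of the arrays with the most common record. Then $|\cA|\ge(q/2)^{st}$, because \eqref{e:arraycond} gives
\[
 \bigl((t+1)t^{2p}\bigr)^{sq}\le t^{4psq}\le2^{msq}=2^{st}. \qedhere
\]
\end{proof}

We also need to write palettes in binary. Put $n=6mL$.

\begin{lemma}\label{l:code}
There is a map $E$ from the $m$-subsets of $[t]$ to $\{0,1\}^n$ such that $E(P)$ and $E(P')$ differ in at least $m$ coordinates whenever $P\ne P'$.
\end{lemma}
\begin{proof}
By Hoeffding's inequality, a Hamming ball of radius $n/4$ contains at most $2^ne^{-n/8}$ strings. A greedy choice therefore gives at least $e^{n/8}\ge2^{mL}\ge t^m$ strings at pairwise distance greater than $n/4\ge m$.
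\end{proof}

\section{Step 3: Guessing with short lists}
Let $\cM$ be a finite nonempty set, whose elements we call \emph{messages}. Let $B\ge2$ and $D,a,J_0\ge1$ be integers, and define
\begin{equation}\label{e:guessdef}
 K=2D-1,\quad p_0=(2B)^Da,\quad p=\binom KD p_0,\quad J=\binom KD J_0 .
\end{equation}
In this section we assume
\begin{equation}\label{e:guesscond}
 a\ge16B\ln|\cM|\qquad\text{and}\qquad J_0\ge16B\ln(3Bp_0).
\end{equation}
The values to be guessed will be strings of $D$ digits from $[B]$. We begin with one digit.

\begin{lemma}\label{l:digit}
There is a map $f\colon\cM\to[B]^{p_0}$ with the following property. For every $Z\subseteq[p_0]$ with $|Z|\ge a$ and every $\beta\in[B]^Z$, fewer than $J_0$ messages $\mu$ satisfy
\begin{equation}\label{e:bad}
 \bigl|\{z\in Z : f(\mu)_z=\beta_z\}\bigr|<\frac{|Z|}{2B}.
\end{equation}
\end{lemma}
\begin{proof}
Choose all the digits $f(\mu)_z$ independently and uniformly. Fix $Z$ and $\beta$, and let $b=|Z|\ge a$. By Chernoff's inequality, each message satisfies \eqref{e:bad} with probability at most $e^{-b/(8B)}$, independently of the others.

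There are at most $(Bp_0)^b$ pairs $(Z,\beta)$ with $|Z|=b$, and at most $|\cM|^{J_0}\le e^{J_0b/(16B)}$ sets of $J_0$ messages. So the property fails with probability at most
\[
 \sum_{b\ge a}\Bigl(Bp_0\,e^{-J_0/(16B)}\Bigr)^b\le\sum_{b\ge1}3^{-b}<1 . \qedhere
\]
\end{proof}

In the next lemma the guesses depend on $K$ messages. Two features will matter. The list for a message depends only on the true values and the earlier messages. Also, when every guess is wrong, more than half of the messages lie in their lists.

\begin{lemma}\label{l:guess}
There is a map $\Phi\colon\cM^K\to([B]^D)^p$, together with sets
\[
 \cL_\ell(\alpha;\mu_1,\ldots,\mu_{\ell-1})\subseteq\cM
\]
of size at most $J$, defined for $\ell\in[K]$, $\alpha\in([B]^D)^p$ and $\mu_1,\ldots,\mu_{\ell-1}\in\cM$, such that the following holds. If $\Phi(\mu_1,\ldots,\mu_K)$ differs from $\alpha$ in all $p$ positions, then
\begin{equation}\label{e:listed}
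 \mu_\ell\in\cL_\ell(\alpha;\mu_1,\ldots,\mu_{\ell-1})
\end{equation}
for at least $D$ values of $\ell$.
\end{lemma}
\begin{proof}
Index the $p$ positions by pairs $(I,z)$, where $I=\{\ell_1<\cdots<\ell_D\}\subseteq[K]$ and $z\in[p_0]$. With $f$ from Lemma~\ref{l:digit}, put
\[
 \Phi(\mu_1,\ldots,\mu_K)_{I,z}=\bigl(f(\mu_{\ell_1})_z,\ldots,f(\mu_{\ell_D})_z\bigr).
\]
For $0\le d\le D$, let $Z_d(I)$ be the set of $z\in[p_0]$ for which this string agrees with $\alpha_{I,z}$ in its first $d$ digits. It depends only on $\alpha$ and $\mu_{\ell_1},\ldots,\mu_{\ell_d}$.

To define $\cL_\ell$, consider each $I$ that contains $\ell$, say with $\ell=\ell_d$. If $|Z_{d-1}(I)|\ge a$, put into $\cL_\ell$ every message that satisfies \eqref{e:bad}, where $Z=Z_{d-1}(I)$ and $\beta_z$ is the $d$th digit of $\alpha_{I,z}$. The resulting set depends only on $\alpha$ and $\mu_1,\ldots,\mu_{\ell-1}$, and its size is at most $\binom KDJ_0=J$.

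Suppose every guess is wrong, and fix $I$. Since $Z_0(I)=[p_0]$ and $Z_D(I)=\varnothing$, there is a least $d\ge1$ with $|Z_d(I)|<|Z_{d-1}(I)|/(2B)$. By minimality,
\[
 |Z_{d-1}(I)|\ge p_0/(2B)^{d-1}\ge a,
\]
so \eqref{e:listed} holds for $\ell=\ell_d$. Thus every $D$-subset of $[K]$ contains an index satisfying \eqref{e:listed}. At most $D-1$ of the $2D-1$ indices can therefore fail it.
\end{proof}

\section{Step 4: The colouring}
Let $F$ be a test on $\Fq^s$ with values in $[B]^D$ and no homogeneous set of $k$ words. Let $H\ge2$ be an integer, and take $\cM=\{0,1\}^{H\times J}$ with some fixed linear order. Assume \eqref{e:arraycond}, \eqref{e:guessdef} and \eqref{e:guesscond}, and also that $J\le m$. We will choose the parameters at the end of the section.

A \emph{cell} is an element of the grid $[H]^K$. One cell precedes another if it is smaller in the \emph{last} coordinate in which they differ. For a cell $i$ and $\ell\in[K]$, the \emph{grid line} $\Lambda_\ell(i)$ consists of the $H$ cells that agree with $i$ outside coordinate $\ell$. We call $\ell$ its \emph{direction}.

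A \emph{vertex} $x$ assigns an array $x_i\in\cA$ to each cell $i$. The words of that array are written $x_{i,c}$. There are two kinds of colour:
\begin{itemize}
\item a main colour $(i,c)$ for each cell $i$ and each $c\in[t]$;
\item an auxiliary colour $(\Lambda,\sigma,g)$ for each grid line $\Lambda$, each stage $\sigma$ and each $g\in[n]$.
\end{itemize}

Let $x$ and $y$ be distinct vertices. They \emph{split at} $(i,\sigma)$ if $i$ is the first cell with $x_i\ne y_i$, and $\sigma$ is the first stage at which the palettes $P=P_\sigma(x_i)$ and $P'=P_\sigma(y_i)$ differ. We order splits first by cell and then by stage. Attach the following data to the ordered pair $(x,y)$.
\begin{itemize}
\item Let $c_1<\cdots<c_p$ be the first $p$ elements of $P\setminus P'$, and put
\[
 \alpha(x,y)=\bigl(F(x_{i,c_z},\,y_{i,c_z})\bigr)_{z\in[p]}.
\]
This is well defined by Lemmas \ref{l:order} and~\ref{l:arrays}.
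\item Let $g_0<\cdots<g_{J-1}$ be the first $J$ coordinates in which $E(P)$ and $E(P')$ differ. These exist by Lemma~\ref{l:code}, and they are the same for $(y,x)$.
\item For $\ell\in[K]$, define the message
\[
 \mu_\ell(x,y)=\Bigl(E\bigl(P_\sigma(x_{i'})\bigr)_{g_e}\Bigr)_{i'\in\Lambda_\ell(i),\ 0\le e<J}\in\cM ,
\]
and write $\mu(x,y)=(\mu_1(x,y),\ldots,\mu_K(x,y))$.
\item Write $\cL_\ell(x,y)=\cL_\ell\bigl(\alpha(x,y);\mu_1(x,y),\ldots,\mu_{\ell-1}(x,y)\bigr)$.
\end{itemize}
The sequences $(c_z)$ and $(g_e)$, and the messages $\mu(x,y)$, depend on $y$ only through the split and the palette $P'$.

We colour the edge $xy$ by the first of the following rules that applies. Where a rule allows several choices, we take any one.

\smallskip\noindent
\textbf{Rule 1.} Suppose that, for one of the two orderings $(x,y)$ of the endpoints, there is a position $z$ with $\Phi(\mu(x,y))_z=\alpha(x,y)_z$. Give $xy$ the main colour $(i,c_z)$, where $c_z$ is taken from that ordering.

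\smallskip\noindent
\textbf{Rule 2.} Otherwise Lemma~\ref{l:guess} applies to both orderings. Since $2D>K$, there is an $\ell$ such that
\[
 \mu_\ell(x,y)\in\cL_\ell(x,y)\qquad\text{and}\qquad\mu_\ell(y,x)\in\cL_\ell(y,x).
\]
Let $\rho(x,y),\rho(y,x)\in\{0,\ldots,J-1\}$ be the positions of these two messages in their lists, using the order on $\cM$. Let $e$ be the residue of $\rho(x,y)+\rho(y,x)$ modulo~$J$. Give $xy$ the auxiliary colour $(\Lambda_\ell(i),\sigma,g_e)$.

\begin{lemma}\label{l:maincol}
No main colour contains a $K_k$.
\end{lemma}
\begin{proof}
Consider a clique of colour $(i,c)$. Each of its edges splits in cell $i$, at a stage where exactly one endpoint has $c$ in its palette. That endpoint is the one that came first in the ordering used by Rule~1, and it has the lexicographically smaller word by Lemma~\ref{l:order}. In particular the words $x_{i,c}$, for $x$ in the clique, are distinct. It suffices to show that they form a homogeneous set.

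Take distinct $x,y,y'$ in the clique with $x_{i,c}\prec_j y_{i,c}$ and $x_{i,c}\prec_j y'_{i,c}$. Both $xy$ and $xy'$ split at $(i,\sigma)$, where $\sigma=(j,h)$ and $h$ is the $j$th letter of $x_{i,c}$. So $y$ and $y'$ do not split before $(i,\sigma)$. They do not split at $(i,\sigma)$ either, because $yy'$ has colour $(i,c)$ while neither has $c$ in its palette there. Hence $P_\sigma(y_i)=P_\sigma(y'_i)$.

It follows that $\mu(x,y)=\mu(x,y')$, and that $c=c_z$ with the same $z$ for both pairs. Rule~1 now gives
\[
 F(x_{i,c},y_{i,c})=\Phi(\mu(x,y))_z=F(x_{i,c},y'_{i,c}). \qedhere
\]
\end{proof}

\begin{lemma}\label{l:auxcol}
No auxiliary colour contains a triangle.
\end{lemma}
\begin{proof}
Suppose there is a triangle of colour $(\Lambda,\sigma,g)$, where $\Lambda$ has direction $\ell$. For a vertex $x$ and $i\in\Lambda$, put $b_i(x)=E(P_\sigma(x_i))_g\in\{0,1\}$. Each edge of the triangle splits at $(i,\sigma)$ for some $i\in\Lambda$, and its endpoints then have different values of $b_i$.

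Let $(i,\sigma)$ be the earliest of the three splits. Two of the vertices, say $x$ and $x'$, have the same value of $b_i$. They must therefore split at $(i',\sigma)$ for a later cell $i'\in\Lambda$, and
\begin{equation}\label{e:bit}
 b_{i'}(x)\ne b_{i'}(x').
\end{equation}
In particular $x_i=x'_i$, and the third vertex $y$ splits from both $x$ and $x'$ at $(i,\sigma)$.

Since $x_i=x'_i$, the pairs $(y,x)$ and $(y,x')$ carry identical data, so $\rho(y,x)=\rho(y,x')$. The edges $xy$ and $x'y$ have the same sequence $g_0,\ldots,g_{J-1}$ and the same colour. By Rule~2, it follows that $\rho(x,y)=\rho(x',y)$.

Next, $x_i=x'_i$ gives $\alpha(x,y)=\alpha(x',y)$. If $\ell'<\ell$, every cell of $\Lambda_{\ell'}(i)$ precedes $i'$, because the last coordinate in which it differs from $i'$ is coordinate $\ell$, where it agrees with $i$. The vertices $x$ and $x'$ agree on all such cells, so $\mu_{\ell'}(x,y)=\mu_{\ell'}(x',y)$. Consequently $\cL_\ell(x,y)=\cL_\ell(x',y)$.

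Thus $\mu_\ell(x,y)$ and $\mu_\ell(x',y)$ occupy the same position in the same list, and are equal. Their entries for the cell $i'$ and the coordinate $g$ are $b_{i'}(x)$ and $b_{i'}(x')$. This contradicts \eqref{e:bit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:reduce}]
Let $r$ be large, and put
\[
 L=\lceil\log r\rceil,\quad \Delta=\sqrt{L\log L},\quad
 D=\bigl\lceil\sqrt{L/\log L}\,\bigr\rceil,\quad H=L^3 .
\]
For a prime $q\le\sqrt r$, put
\[
 B=\bigl\lceil(\kappa q)^{1/D}\bigr\rceil,\qquad J_0=16BL,\qquad a=16BHJ,
\]
with $K,J,p_0,p$ given by \eqref{e:guessdef}. Since $B^D\ge\kappa q$, we may regard the test as taking values in $[B]^D$.

We have $B\le2(\kappa q)^{1/D}$, $L/D\le\Delta$ and $D\log L\le2\Delta$. Hence $B^D\le2^D\kappa q$, while each of $B$, $J$, $a$, $4^D$ and $H^K$ is at most $2^{O(\Delta)}$. So there is a constant $C_1\ge1$, independent of $q$ and $r$, such that
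\[
 4pL\le q\,2^{C_1\Delta}\qquad\text{and}\qquad 4H^K\le2^{C_1\Delta}.
\]
By Bertrand's postulate we can choose the prime $q$ with
\[
 \tfrac12\sqrt r\,2^{-C_1\Delta}\le q\le\sqrt r\,2^{-C_1\Delta}.
\]
Finally, put
\[
 m=\Bigl\lfloor\frac{r}{(1+1/L)\,qH^K}\Bigr\rfloor,\qquad t=qm .
\]

We now check the assumptions. We have $t\le r\le2^L$ and
\[
 m\ge\frac{r}{4qH^K}\ge q\,2^{C_1\Delta}\ge4pL,
\]
which gives \eqref{e:arraycond}. Also $J\le a\le p\le m$. The first inequality of \eqref{e:guesscond} holds because $\ln|\cM|\le HJ$. The second holds because $3Bp_0\le\sqrt r\,2^{O(\Delta)}\le e^L$.

There are $KH^{K-1}$ grid lines, so the number of colours is
\[
 H^Kt+KH^{K-1}\cdot sq\cdot6mL
 =H^Kt\Bigl(1+\frac{6sK}{L^2}\Bigr)
 \le H^Kt\Bigl(1+\frac1L\Bigr)\le r .
\]
By Lemmas \ref{l:maincol} and~\ref{l:auxcol}, there is no monochromatic $K_k$.

Since $m\ge L$, we have $H^Kt\ge(1-2/L)\,r$. By Lemma~\ref{l:arrays}, the logarithm of the number of vertices is therefore
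\[
 H^K\log|\cA|\ge sH^Kt\,(\log q-1)\ge sr\bigl(\tfrac12\log r-O(\Delta)\bigr).
\]
This proves Theorem~\ref{t:reduce}, and with it Theorem~\ref{t:main}.
\end{proof}

The restriction to $k\le5$ was used only in Step~1. A test on $\Fq^{k-2}$ with $O(q)$ values and no homogeneous set of $k$ words would give $R_r(k)\ge r^{(k-2)r/2-o(r)}$. We do not know whether such tests exist for $k\ge6$, nor whether the exponents in Theorem~\ref{t:main} are best possible.

\end{document}
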